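\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Cp}{\operatorname{Cap}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\avg}[1]{\langle #1\rangle}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The spherical maximal function and capacity]{Weighted inequalities of the spherical maximal function and Riesz capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 42B25, Secondary 31B15, 28A75}
\keywords{Spherical maximal function, two-weight inequality, capacity, sphere packing}

\begin{abstract}
Let $d\ge3$ and $2\le p<\infty$. We characterize all measures $\mu$ for which the local spherical maximal operator maps $L^p(\R^d)$ to $L^p(\mu)$, in terms of the capacity of the kernel $|x-y|^{-1}$. For the global operator we prove a Fefferman--Stein inequality with a converse, and we solve the two-weight problem when the weight on the right belongs to $A_1$. We also show that a set consists of the centers of spheres with null union if and only if it has capacity zero. The capacity criterion is false for $p<2$, and in the plane it is false for every $p<\infty$.
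\end{abstract}

\maketitle

\section{Introduction}

For a Borel function $f$ on $\R^d$, $d\geq2$, let $\mathcal A_tf(x)$ be the mean of $f$ over the sphere $S(x,t)$ with center $x$ and radius $t$. The global and the local spherical maximal functions are
\[
Mf(x)=\sup_{t>0}\mathcal A_t|f|(x),\qquad M_Rf(x)=\sup_{R\le t\le 2R}\mathcal A_t|f|(x).
\]
By the theorems of Stein \cite{S2} and Bourgain \cite{B}, $M$ is bounded on $L^p$ exactly for $p>d/(d-1)$.

Power weights are now understood. For such $p$, Duoandikoetxea and Vega \cite{DV} proved boundedness on $L^p(|x|^\alpha)$ when $1-d<\alpha<(d-1)p-d$. J.~Lee \cite{Lee} reached the critical weight $|x|^{1-d}$ for $d=2$, and for $d\ge3$, $p\ge2$. The remaining exponents were settled in \cite{FLLRS} and \cite{BCSS}. For general weights there are sufficient conditions \cite{DV,CGG,La}, and Fraccaroli, Roos and Seeger \cite{FRS} describe the problem of a characterization as wide open.

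A parallel line of work concerns singular measures and unions of spheres. A set which contains a sphere about every point of a set of dimension greater than $1$ has positive measure. This is due to Mitsis \cite{Mi} for $d\ge3$ (see also Oberlin \cite{O}) and to Wolff \cite{W} for $d=2$. Maximal estimates relative to measures with $\mu(B(x,r))\le r^s$, $s>1$, can be found in \cite{IKSTU,HKL}. On the other hand, Talagrand \cite{T} constructed a planar null set containing a circle about every point of a line. Thus the number $1$ is critical here, just as it is for the weight $|x|^{1-d}$, which gives mass about $r$ to $B(0,r)$.

We find the exact condition behind both problems when $d\ge3$ and $p\geq2$. For a measure $\nu$ and a compact set $K$, put
\[
I(\nu)=\iint\frac{d\nu(x)d\nu(y)}{|x-y|},\qquad \Cp(K)=\sup\{I(\nu)^{-1}:\supp\nu\subset K,\ \nu(K)=1\}.
\]
For other sets, $\Cp$ denotes the outer capacity. Given a Radon measure $\mu$ and a ball $B$ of radius $r_B$, define
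\[
[\mu]_B=r_B^{1-d}\sup_{K\subset B\text{ compact}}\frac{\mu(K)}{\Cp(K)},\qquad \mathcal C\mu(y)=\sup_{B\ni y}\,[\mu]_B,
\]
with $0/0=0$. Since $\Cp(B)\approx r_B$, the function $\mathcal C\mu$ dominates the Hardy--Littlewood maximal function $M_{HL}\mu$. Our main theorem says that $\mathcal C$ plays for $M$ the role which $M_{HL}$ plays in the inequality of Fefferman and Stein \cite{FS}.

\begin{thm}\label{main}
Let $d\ge3$ and $2\le p<\infty$, and let $\mu$ be a Radon measure.
\begin{enumerate}
\item If $\mathcal C\mu\not\equiv\infty$, then for every Borel function $f$,
\[
\int (Mf)^p\,d\mu\le C_d\int|f|^p\,\mathcal C\mu\,dy.
\]
\item Conversely, let $v\geq0$ be locally integrable. If $\int(Mf)^pd\mu\le\int|f|^pv$ for all indicator functions $f$, then $\mathcal C\mu\le C_d\,M_{HL}v$.
\end{enumerate}
\end{thm}

For $v\in A_1$ the two statements match. The resulting characterization holds in a larger class. Let $S_\epsilon(x,t)=\{y:||y-x|-t|\le\epsilon\}$, and consider weights with
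\begin{equation}\label{class}
\sup_{x\in\R^d,\ 0<\epsilon\le t}\avg{v}_{B(x,t)}\,\avg{v^{-1/(p-2)}}_{S_\epsilon(x,t)}^{\,p-2}<\infty.
\end{equation}
Here $\avg{\cdot}_E$ is the average over $E$, and for $p=2$ the last factor is the essential supremum of $1/v$ on the annulus. Every $A_1$ weight satisfies \eqref{class} for all $p\ge2$.

\begin{thm}\label{two}
Let $d\ge3$ and $2\le p<\infty$. Suppose that $v\in A_1$, or more generally that $v$ satisfies \eqref{class}.
\begin{enumerate}
\item $M$ is bounded from $L^p(v)$ to $L^p(\mu)$ if and only if
\begin{equation}\label{capcond}
\mu(K)\le C\,\Cp(K)\,\frac{v(B)}{r_B}\quad\text{for all balls $B$ and compact $K\subset B$.}
\end{equation}
\item $M$ is bounded on $L^p(v)$ if and only if
\begin{equation}\label{growth}
\frac{v(B(x,\delta))}{\delta}\le C\,\frac{v(B(x,r))}{r}\quad\text{for all $x$ and $0<\delta\le r$.}
\end{equation}
\end{enumerate}
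\end{thm}

For $v=|x|^{1-d}$ we have $v(B(x,r))/r\approx\min\{1,r/|x|\}^{d-1}$, so (2) contains the result of \cite{Lee} for $d\geq3$. For the local operator we can describe exactly how large $M_1f$ can be.

\begin{thm}\label{local}
Let $d\ge3$ and $2\le p<\infty$. For every function $g\geq0$ on a ball $B$ of radius $1$,
\begin{equation}\label{range}
\inf\{\|f\|_p^p: M_1f\ge g\text{ on }B\}\approx\int_0^\infty\Cp(\{g>\lambda\})\lambda^{p-1}d\lambda.
\end{equation}
Moreover, $M_1$ is bounded from $L^p(\R^d)$ to $L^p(\mu)$ if and only if $\mu(K)\le C\Cp(K)$ for all compact sets $K$ contained in a ball of radius $1$.
\end{thm}

We also obtain the exact form of the theorem of Mitsis.

\begin{thm}\label{centers}
Let $d\ge3$ and let $E\subset\R^d$ be any set. There is a Lebesgue null set containing a sphere about every point of $E$ if and only if $\Cp(E)=0$.
\end{thm}

All the necessity statements for capacity come from one construction.

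\begin{prop}\label{random}
Let $d\ge2$ and let $B$ be a ball of radius $R$. There are a random function $\tau:B\to[R,2R]$ and, for each open set $G\subset\R^d$, a random Borel set $F_G\subset5B$ such that $S(x,\tau(x))\subset F_G$ for all $x\in G\cap B$, and
\begin{equation}\label{hit}
\mathbb P(y\in F_G)\le C_d\,\frac{\Cp(G)}{R}\quad\text{for every }y\in\R^d.
\end{equation}
The indicator of $F_G$ is jointly measurable in $y$ and the random parameter.
\end{prop}

\begin{rmk}
The condition in Theorem \ref{local} does not depend on $p$. It is the classical condition for the embedding of the Sobolev space $H^{(d-1)/2}$ in $L^2(\mu)$, and it can be tested on balls; see \cite{AH,KS}. We do not use these facts.
\end{rmk}

\begin{rmk}
Both restrictions $p\geq2$ and $d\geq3$ are needed, as we show in Section \ref{counter}. In particular there is a planar set of positive capacity whose points are the centers of circles with null union. So the plane, which has the same dimensional threshold by \cite{W}, behaves differently at that threshold. We do not obtain a characterization for $p<2$, for $d=2$, or for weights $v$ outside \eqref{class}.
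\end{rmk}

We indicate the ideas and their origins. At one scale, the upper bound is an $L^2$ computation with intersections of annuli, in the spirit of \cite{Mi,O}, followed by Hansson's argument \cite{H} for strong capacitary inequalities. No frequency decomposition is used, so nothing is lost at the critical dimension. The scales can be summed because, when $d\geq3$, a large sphere meets a small one only as much as it meets the ball bounded by the small one. The main new point is the converse. Proposition \ref{random} is modeled on Lyons' theorem \cite{Ly} on percolation and capacity on trees, which Bateman and Katz \cite{BK} applied to Kakeya sets. Our process is not a Bernoulli percolation, and we estimate it by a direct induction. It is essential that \eqref{hit} is uniform in $y$, since this lets us integrate it against an arbitrary weight.

\subsection*{Notations}
\begin{enumerate}
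\item The implicit constants in $\lesssim$ and $\approx$ may depend on $d$, $p$, and the constants in the hypotheses.
\item Balls are open, $\lambda B$ is the concentric dilate of $B$, and $\ell(Q)$ is the side length of a cube $Q$. The operator $M_{HL}$ is uncentered.
\item A weight is locally integrable and positive almost everywhere. We write $v(E)=\int_Ev$.
\end{enumerate}

\section{Preliminaries}

\subsection{Basic properties}\label{basic}
For Borel $f$, the level sets of $Mf$ and $M_Rf$ are analytic, hence measurable for every Radon measure. A Borel function $f\ge0$ in $L^p(v)$ has a lower semicontinuous majorant of nearly the same norm, which is an increasing limit of nonnegative functions in $C_c$. It therefore suffices to prove upper bounds on $L^p(v)$ for $0\le f\in C_c$. By Jensen's inequality,
\begin{equation}\label{jensen}
(M_Rf)^p\le \big(M_R(|f|^{p/2})\big)^2,\qquad p\geq2,
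\end{equation}
and the same holds for $M$.

We use the following facts about capacity; see \cite[Chapter II]{Lan}. The capacity of an open set is the supremum over its compact subsets, and that of any set, compact or not, is the infimum over its open supersets. Capacity is countably subadditive, $\Cp(\lambda E)=\lambda\Cp(E)$, and $\Cp(B)\approx r_B$. Every compact set $K$ carries an equilibrium measure $\nu$, with
\begin{equation}\label{equil}
\nu(K)=\Cp(K),\qquad \int\frac{d\nu(y)}{|x-y|}\le2\quad\text{for all }x\in\R^d.
\end{equation}
Directly from the definition, a measure $\nu$ of finite energy supported in $K$ satisfies
\begin{equation}\label{energy}
\nu(K)^2\le\Cp(K)I(\nu).
\end{equation}

Given a half-open cube $Q_0$, let $\mathcal D$ be the family of its $4$-adic subcubes. The next comparison is standard; see \cite{BP}.

\begin{lem}\label{tree}
If $\nu$ is concentrated on $Q_0$, then $I(\nu)\lesssim\sum_{Q\in\mathcal D}\nu(Q)^2/\ell(Q)$.
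\end{lem}
\begin{proof}
We may take $\ell(Q_0)=1$. On $Q_0\times Q_0$ we have
\[
|x-y|^{-1}\lesssim\sum_{k\ge0}4^k1_{\{|x-y|\le\sqrt d\,4^{-k}\}}.
\]
Each cube of side $4^{-k}$ lies within distance $\sqrt d\,4^{-k}$ of $O(1)$ others. Now use $2\nu(Q)\nu(Q')\le\nu(Q)^2+\nu(Q')^2$.
\end{proof}

\subsection{Intersections of annuli}
Let $\sigma^\epsilon_{x,t}=|S_\epsilon(x,t)|^{-1}1_{S_\epsilon(x,t)}$.

\begin{lem}\label{annuli}
Let $d\ge3$ and $0<\epsilon\le\min\{t,t'\}$. Then
\begin{equation}\label{ann1}
\int\sigma^\epsilon_{x,t}\,\sigma^\epsilon_{x',t'}\,dy\lesssim\frac1{t^{d-2}\,t'\,|x-x'|}.
\end{equation}
If in addition $\epsilon\le R'\le t'\le2R'$ and $t\ge32R'$, then
\begin{equation}\label{ann2}
\int\sigma^\epsilon_{x,t}\,\sigma^\epsilon_{x',t'}\,dy\lesssim\avg{\sigma^\epsilon_{x,t}}_{B(x',10R')}.
\end{equation}
\end{lem}
\begin{proof}
Write $y=x'+\rho\omega$ with $|\rho-t'|\le\epsilon$ and $|\omega|=1$. If $y\in S_\epsilon(x,t)$, then $||y-x|^2-t^2|\le3\epsilon t$. For fixed $\rho$ this confines $2\rho(x'-x)\cdot\omega$ to an interval of length $6\epsilon t$. Since $d\ge3$, a coordinate function has bounded density on the unit sphere. So these $\omega$ have measure $\lesssim\epsilon t/(\rho|x-x'|)$. Integrating against $\rho^{d-1}d\rho$ bounds the volume of the intersection by $C\epsilon^2t\,(t')^{d-2}/|x-x'|$, which gives \eqref{ann1}.

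For \eqref{ann2} we may assume that the annuli meet. Then $|x-x'|\ge t/2$, so the left side is $\lesssim t^{1-d}/R'$. Also $S(x,t)$ passes within $4R'$ of $x'$. Hence $|S_\epsilon(x,t)\cap B(x',10R')|\gtrsim\epsilon (R')^{d-1}$, and the right side is $\gtrsim t^{1-d}/R'$.
\end{proof}

\subsection{Muckenhoupt weights}
We use the basic theory of $A_p$ weights and Carleson measures from \cite{S}. Taking $\epsilon=t$ in \eqref{class} shows that $v\in A_{p-1}\subset A_p$. In particular $v$ is doubling, and for some $\kappa>0$ we have $v(E)\lesssim(|E|/|Q|)^\kappa v(Q)$ whenever $E$ is a subset of a cube $Q$. The following is a variant of the Fefferman--Phong criterion \cite{F}.

\begin{lem}\label{fp}
If $v\in A_p$ satisfies \eqref{growth}, then $d\mu=v\,dx$ satisfies \eqref{capcond}.
\end{lem}
\begin{proof}
Let $Q_0\supset B$ have side $2r_B$, and fix $Q'\in\mathcal D$. Consider the cubes $Q\subset Q'$ of side $4^{-m}\ell(Q')$. By \eqref{growth} and doubling, $v(Q)\lesssim4^{-m}v(Q')$. At most $4^{3m/2}$ of them have $v(Q)>4^{-3m/2}v(Q')$. These fill a fraction at most $4^{-m/2}$ of $Q'$, so their total weight is $\lesssim4^{-\kappa m/2}v(Q')$. Hence
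\[
\sum_{Q\subset Q'}\frac{v(Q)^2}{\ell(Q)}\lesssim\sum_{m\ge0}(4^{-\kappa m/2}+4^{-m/2})\frac{v(Q')^2}{\ell(Q')}\lesssim v(Q')\,\frac{v(B)}{r_B}.
\]
The dyadic Carleson embedding theorem for the measure $v\,dx$, applied to $1_K$, gives $\sum_Qv(K\cap Q)^2/\ell(Q)\lesssim v(K)v(B)/r_B$. By Lemma \ref{tree}, $I(1_Kv)$ has the same bound, and \eqref{energy} finishes the proof.
\end{proof}

\section{Proof of the main theorems}

Throughout this section $d\ge3$, and we take Proposition \ref{random} for granted. By Fubini's theorem, it gives for every locally integrable $v\geq0$
\begin{equation}\label{expect}
M_R1_{F_G}=1\ \text{ on }G\cap B,\qquad \mathbb E\,v(F_G)\lesssim\Cp(G)\,\frac{v(5B)}R.
\end{equation}

\subsection{One scale}
For $0\le f\in C_c$, the function $M_Rf$ is a uniform limit of functions
\begin{equation}\label{lin}
x\mapsto\int f\,\sigma^\epsilon_{x,t(x)}\,dy.
\end{equation}
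Here $t(\cdot)$ is a Borel function with finitely many values in $(R,2R)$, and $\epsilon$ can be taken so small that $[t(x)-\epsilon,t(x)+\epsilon]\subset[R,2R]$. For any Borel $f\geq0$, \eqref{lin} is then at most $M_Rf(x)$.

\begin{lem}\label{strong}
For every Borel function $f$,
\[
\int_0^\infty\Cp(\{M_Rf>\lambda\})\,\lambda\,d\lambda\lesssim R^{1-d}\|f\|_2^2.
\]
\end{lem}
\begin{proof}
The approximation in Section \ref{basic} applies, because a compact subset of an increasing union of open sets lies in one of them. So let $0\le f\in C_c$. For a finite measure $\nu$, \eqref{ann1} gives $\|\int\sigma^\epsilon_{x,t(x)}d\nu(x)\|_2^2\lesssim R^{1-d}I(\nu)$. Therefore
\begin{equation}\label{mean}
\int M_Rf\,d\nu\lesssim R^{(1-d)/2}\|f\|_2\,I(\nu)^{1/2}.
\end{equation}
For finitely many $k\in\Z$, choose compact sets $K_k\subset\{M_Rf>2^k\}$ with equilibrium measures $\nu_k$. Put $\nu=\sum2^k\nu_k$ and $\Sigma=\sum4^k\Cp(K_k)$. Then $\Sigma\le\int M_Rf\,d\nu$, while by \eqref{equil}
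\[
I(\nu)\le2\sum_{j\le k}2^{j+k}\iint\frac{d\nu_j(y)\,d\nu_k(x)}{|x-y|}\le8\Sigma.
\]
Now \eqref{mean} yields $\Sigma\lesssim R^{1-d}\|f\|_2^2$. Take the supremum over the sets $K_k$.
\end{proof}

Suppose that a measure $\mu_R$ satisfies
\begin{equation}\label{a}
\mu_R(K)\le R^{d-1}\Cp(K)\quad\text{for compact $K$ contained in a ball of radius $R$.}
\end{equation}
Tile $\R^d$ by cubes $Q$ of diameter $R$. On $Q$, the function $M_Rf$ depends only on the restriction $f_Q$ of $f$ to the $2R$-neighborhood of $Q$. Thus
\[
\mu_R(Q\cap\{M_Rf>\lambda\})\le R^{d-1}\Cp(\{M_Rf_Q>\lambda\}).
\]
Applying Lemma \ref{strong} and summing over $Q$, we obtain
\begin{equation}\label{single}
\int(M_Rf)^2d\mu_R\lesssim\|f\|_2^2.
\end{equation}

\begin{proof}[Proof of Theorem \ref{local}]
The inequality $\gtrsim$ in \eqref{range} follows from Lemma \ref{strong} and \eqref{jensen}. For the reverse inequality, fix $\eta>0$ and choose open sets $G_k\supset\{g>2^k\}$, $k\in\Z$, with
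\[
\Cp(G_k)\le\Cp(\{g>2^k\})+\eta2^{-kp-|k|}.
\]
By \eqref{expect} with $v=1$, there are Borel sets $F_k$ with $|F_k|\lesssim\Cp(G_k)$ and $M_11_{F_k}=1$ on $G_k\cap B$. The function $f=\sup_k2^{k+1}1_{F_k}$ satisfies $M_1f\ge g$ on $B$ and $\|f\|_p^p\lesssim\sum_k2^{kp}\Cp(G_k)$. Letting $\eta\to0$ proves \eqref{range}.

In the last assertion, sufficiency follows from \eqref{single} and \eqref{jensen}, and necessity follows from \eqref{range} with $g=1_K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{centers}]
Let $N$ be a null set containing such spheres. We may assume that $N$ is Borel. Then $E\subset\bigcup_{R\in2^\Z}\{M_R1_N>1/2\}$, and each of these sets has capacity zero by Lemma \ref{strong}.

Conversely, let $\Cp(E)=0$. We may assume that $E$ lies in a ball $B$ of radius $1$. Choose open sets $G_n\supset E$ with $\Cp(G_n)\to0$. The set $N=\bigcap_nF_{G_n}$ contains $S(x,\tau(x))$ for every $x\in E$, because $\tau$ does not depend on $n$. By \eqref{expect}, $\mathbb E|N|=0$.
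\end{proof}

\subsection{All scales}
From now on $R$ and $R'$ range over $2^\Z$.

\begin{lem}\label{carleson}
Suppose that each $\mu_R$ satisfies \eqref{a}, and that
\begin{equation}\label{b}
\sum_{R'\le R}\mu_{R'}(B)\le R^d\quad\text{for every ball $B$ of radius $R$.}
\end{equation}
Then $\sum_R\int(M_Rf)^2d\mu_R\lesssim\|f\|_2^2$ for every Borel function $f$.
\end{lem}
\begin{proof}
We may assume that $0\le f\in C_c$, that only finitely many $R$ occur, and that any two of them differ by a factor of at least $32$. Linearize each $M_R$ as in \eqref{lin}, with radii $t_R(x)$ and a common small $\epsilon$. Let $g_R\ge0$ be bounded and compactly supported, with $\sum_R\int g_R^2\,d\mu_R\le1$, and put
\[
H_R=\int\sigma^\epsilon_{x,t_R(x)}\,g_R(x)\,d\mu_R(x),\qquad H=\sum_RH_R\in L^2.
\]
By duality it is enough to show that $\|H\|_2\lesssim1$.

The dual form of \eqref{single} gives $\sum_R\|H_R\|_2^2\lesssim1$. For the cross terms, \eqref{ann2} and the Cauchy--Schwarz inequality give
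\begin{align*}
\sum_{R'}\int H_{R'}\sum_{R>R'}H_R\,dy&\lesssim\sum_{R'}\int g_{R'}(x')\avg{H}_{B(x',10R')}\,d\mu_{R'}(x')\\
&\le\Big(\sum_{R'}\int\avg{H}_{B(x',10R')}^2\,d\mu_{R'}(x')\Big)^{1/2}\lesssim\|H\|_2.
\end{align*}
The last step is Carleson's embedding theorem, whose hypothesis is \eqref{b}. Thus $\|H\|_2^2\lesssim1+\|H\|_2$.
\end{proof}

In the next two proofs we replace $Mf$ by the maximum of $M_Rf$ over a finite set of scales, which is enough by monotone convergence. We partition $\R^d$ into measurable sets $E_R$ such that this maximum equals $M_Rf$ on $E_R$.

\begin{proof}[Proof of Theorem \ref{main}]
(1) By \eqref{jensen} we may take $p=2$. If $B\subset B'$, then $[\mu]_B\le(r_{B'}/r_B)^{d-1}[\mu]_{B'}$. Hence the hypothesis $\mathcal C\mu\not\equiv\infty$ makes every $[\mu]_B$ finite. The function $x\mapsto[\mu]_{B(x,10R)}$ is lower semicontinuous, and it is positive on $\supp\mu$. So the sets
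\[
E_{R,m}=\{x\in E_R:2^{m-1}<[\mu]_{B(x,10R)}\le2^m\},\qquad m\in\Z,
\]
partition $\R^d$ up to a $\mu$-null set. Let $\Omega_m=\{\mathcal C\mu>2^{m-1}\}$. If $x\in E_{R,m}$, then $B(x,10R)\subset\Omega_m$, and therefore $M_Rf(x)=M_R(f1_{\Omega_m})(x)$.

Fix $m$. We claim that the measures $\mu_R=c\,2^{-m}\mu|_{E_{R,m}}$ satisfy the hypotheses of Lemma \ref{carleson} for a small $c=c_d$. If a set $K$ as in \eqref{a} contains a point $x\in E_{R,m}$, then $K\subset B(x,10R)$, and so $\mu(K)\le2^m(10R)^{d-1}\Cp(K)$. This gives \eqref{a}.

For \eqref{b}, apply Vitali's covering lemma to the balls $B(x,2R')$ with $x\in B\cap E_{R',m}$ and $R'\le R$. We obtain disjoint balls $B(x_i,2R_i)\subset3B$ such that the balls $B(x_i,10R_i)$ cover all these points $x$. Moreover $\mu(B(x_i,10R_i))\lesssim2^mR_i^d$. Since the sets $E_{R',m}$ are disjoint,
\[
\sum_{R'\le R}\mu(B\cap E_{R',m})\lesssim2^m\sum_iR_i^d\lesssim2^mR^d.
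\]
This proves the claim. Lemma \ref{carleson} now gives
\[
\sum_m\sum_R\int_{E_{R,m}}(M_Rf)^2d\mu\lesssim\sum_m2^m\int_{\Omega_m}|f|^2\,dy\le4\int|f|^2\,\mathcal C\mu\,dy.
\]

(2) Let $K\subset B$ be compact and let $G\supset K$ be open. The hypothesis for $f=1_{F_G}$ gives $\mu(K)\le v(F_G)$. Take the expectation, use \eqref{expect}, and take the infimum over $G$. This yields
\begin{equation}\label{nec}
\mu(K)\lesssim\Cp(K)\,\frac{v(5B)}{r_B}.
\end{equation}
Hence $[\mu]_B\lesssim\avg{v}_{5B}\le M_{HL}v(y)$ for every $y\in B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{two}]
(1) Necessity follows from \eqref{nec}, since $v$ is doubling. Suppose that \eqref{capcond} holds. Then $\mu(B)\lesssim v(B)$ for all balls, so $d\mu\lesssim v\,dx$. Let $0\le f\in C_c$, and put $h=f^{p/2}v^{1/2}$ and $v_R(x)=\avg{v}_{B(x,R)}$. For $R<t<2R$ and small $\epsilon$, H\"older's inequality on $S=S_\epsilon(x,t)$ and \eqref{class} give
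\[
\avg{f}_S^p\le\avg{h}_S^2\,\avg{v^{-1/(p-2)}}_S^{p-2}\lesssim\frac{(M_Rh(x))^2}{v_R(x)}.
\]
Letting $\epsilon\to0$, we get $(M_Rf)^p\lesssim(M_Rh)^2/v_R$. Since $\|h\|_2^2=\int f^pv$, it remains to check that Lemma \ref{carleson} applies to $d\mu_R=c\,1_{E_R}v_R^{-1}d\mu$ for a small $c>0$.

Condition \eqref{a} follows from \eqref{capcond} and doubling. For \eqref{b}, Jensen's inequality gives $v_{R'}(x)^{-1}\le\avg{v^{-1/p}}^p_{B(x,R')}$. The sets $E_{R'}$ are disjoint and $v\in A_p$, so
\[
\sum_{R'\le R}\int_{B\cap E_{R'}}\frac{d\mu}{v_{R'}}\lesssim\int\big(M_{HL}(v^{-1/p}1_{2B})\big)^pv\,dx\lesssim|2B|.
\]

(2) For $d\mu=v\,dx$, condition \eqref{capcond} with $K$ a closed ball gives \eqref{growth}. The converse implication is Lemma \ref{fp}.
\end{proof}

\section{Proof of Proposition \ref{random}}

Put $a=18\sqrt d$. By scaling we may assume that $R=8a/3$. The ball $B$ is covered by $O(1)$ disjoint half-open unit cubes which meet it. It is enough to construct $\tau$ and $F_G$ for one such cube $Q_0$ and then take the union.

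Let $\xi_Q$, $Q\in\mathcal D$, be independent random variables, with $\xi_Q$ uniformly distributed on $[-a\ell(Q),a\ell(Q)]$. For $x\in Q_0$ and $L\in\mathcal D$ define
\[
\tau(x)=4a+\sum_{Q\ni x}\xi_Q,\qquad \tau_L=4a+\sum_{Q\supseteq L}\xi_Q.
\]
Both lie in $[R,2R]$, and $|\tau(x)-\tau_L|\le a\ell(L)/3$ for $x\in L$. Let $x_L$ be the center of $L$ and let $b=a/3+\sqrt d/2$. The annulus
\[
F_L=\{y:||y-x_L|-\tau_L|\le b\,\ell(L)\}
\]
lies in $5B$ and contains $S(x,\tau(x))$ for every $x\in L$.

The set $G\cap Q_0$ is the disjoint union of the maximal cubes $L\in\mathcal D$ with $\overline L\subset G$. Let $F_G$ be the union of the corresponding annuli $F_L$. By monotone convergence, it suffices to prove that
\begin{equation}\label{goal}
\mathbb P\Big(y\in\bigcup_{L\in\mathcal L}F_L\Big)\lesssim\Cp\Big(\bigcup_{L\in\mathcal L}\overline L\Big)
\end{equation}
for every finite nonempty family $\mathcal L\subset\mathcal D$ of disjoint cubes and every $y$.

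\subsection{A recursion}
Fix $y$ and $\mathcal L$, and put $\rho_Q=|y-x_Q|$. Let $\mathcal T$ be the finite tree of the cubes in $\mathcal D$ which contain a member of $\mathcal L$. For $Q\in\mathcal T$ and $u\in\R$, let $h_Q(u)$ be the probability that
\begin{equation}\label{event}
\Big|\rho_L-u-\sum_{L\subseteq Q'\subsetneq Q}\xi_{Q'}\Big|\le b\,\ell(L)\quad\text{for some }L\in\mathcal L,\ L\subseteq Q.
\end{equation}
Define
\[
p_Q(u)=\mathbb E\,h_Q(u+\xi_Q),\qquad m_Q=\int h_Q\,du=\int p_Q\,du>0.
\]
The probability in \eqref{goal} equals $p_{Q_0}(4a)$, which is at most $m_{Q_0}/(2a)$.

In \eqref{event} we have $|\rho_L-\rho_Q|\le\sqrt d\,\ell(Q)/2$, and the sum has absolute value at most $a(\ell(Q)-\ell(L))/3$. Hence
\begin{equation}\label{support}
h_Q(u)=0\quad\text{unless}\quad|u-\rho_Q|\le(a/3+\sqrt d)\,\ell(Q).
\end{equation}

Now let $Q\in\mathcal T\setminus\mathcal L$. Let $Q_i$ be its children in $\mathcal T$, and put $\ell'=\ell(Q)/4$ and $m_i=m_{Q_i}$. We have $|\rho_{Q_i}-\rho_Q|\le2\sqrt d\,\ell'$ and $a/3+3\sqrt d=a/2$. By \eqref{support}, every $h_{Q_i}$ therefore vanishes outside the interval
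\[
J=[\rho_Q-a\ell'/2,\ \rho_Q+a\ell'/2].
\]
Since $\xi_{Q_i}$ is uniform on $[-a\ell',a\ell']$, it follows that
\begin{equation}\label{flat}
p_{Q_i}(u)=\frac{m_i}{2a\ell'}\quad\text{for all }u\in J.
\end{equation}

The event \eqref{event} is the union of independent events with probabilities $p_{Q_i}(u)$. So $h_Q\le\sum_ip_{Q_i}-p_{Q_j}p_{Q_k}$ for any $j\ne k$. Integrate in $u$, use \eqref{flat} on $J$, and choose the pair with the largest product $m_jm_k$. With
\[
s=\sum_im_i,\qquad D=\sum_{j\ne k}m_jm_k,\qquad \Lambda=16^da,
\]
we obtain
\begin{equation}\label{rec}
m_Q\le s-\frac{D}{\Lambda\,\ell(Q)}.
\end{equation}
If there is only one child, then $D=0$ and \eqref{rec} is an equality.

\subsection{A measure of small energy}
For distinct $x,x'\in Q_0$, let $Q(x,x')$ be the smallest cube of $\mathcal D$ containing both. For a measure $\nu$ on $Q_0$ without atoms, put
\[
\mathcal E(\nu)=\iint\frac{d\nu(x)\,d\nu(x')}{\ell(Q(x,x'))}.
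\]
Since $\sum_{Q\ni x,x'}\ell(Q)^{-1}\le\frac43\ell(Q(x,x'))^{-1}$, Lemma \ref{tree} gives $I(\nu)\lesssim\mathcal E(\nu)$.

We claim that for each $Q\in\mathcal T$ there is a probability measure $\nu_Q$ on the union of the cubes of $\mathcal L$ inside $Q$ such that
\begin{equation}\label{claim}
m_Q\,\mathcal E(\nu_Q)\le\Lambda.
\end{equation}
For $L\in\mathcal L$ take normalized Lebesgue measure on $L$. Then $m_L=2b\,\ell(L)$ and
\[
\mathcal E(\nu_L)\le\ell(L)^{-1}\sum_{k\ge0}4^{k(1-d)}\le\tfrac43\ell(L)^{-1},
\]
so \eqref{claim} holds. Next let $Q\in\mathcal T\setminus\mathcal L$, assume \eqref{claim} for its children, and put $\nu_Q=\sum_i(m_i/s)\nu_{Q_i}$. Points in different children have $Q(x,x')=Q$. Thus, with $\theta=D/(\Lambda s\,\ell(Q))$,
\[
\mathcal E(\nu_Q)=\sum_i\frac{m_i^2}{s^2}\,\mathcal E(\nu_{Q_i})+\frac{D}{s^2\ell(Q)}\le\frac\Lambda s(1+\theta).
\]
By \eqref{rec}, $m_Q\le s(1-\theta)$. The product of the two bounds is at most $\Lambda$, which proves \eqref{claim}.

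Taking $Q=Q_0$, we conclude that
\[
m_{Q_0}\le\frac{\Lambda}{\mathcal E(\nu_{Q_0})}\lesssim\frac1{I(\nu_{Q_0})}\le\Cp\Big(\bigcup_{L\in\mathcal L}\overline L\Big).
\]
The measure $\nu_{Q_0}$ depends on $y$, but the final bound does not. This proves \eqref{goal} and the proposition.\qed

\section{The cases $p<2$ and $d=2$}\label{counter}

\subsection{Exponents below two}
Let $d\geq3$ and $1\le p<2$. Write $x=(x',x_d)$ and choose $\alpha$ with $\max\{0,p+d-3\}<\alpha<d-1$. The weight $v=|x'|^{-\alpha}$ belongs to $A_1$. It satisfies \eqref{growth}, because $v(B(x,r))\approx r^d\max\{r,|x'|\}^{-\alpha}$. By Lemma \ref{fp}, $\mathcal Cv\lesssim v$.

Let $f$ be the indicator of the $\delta$-neighborhood of $\{|y'|=1,\ y_d=0\}$. Using the radius $(1+x_d^2)^{1/2}$, we see that $M_1f(x)\gtrsim\delta$ when $|x'|\le\delta/2$ and $|x_d|\le1$. Hence
\[
\int_{B(0,2)}(M_1f)^pv\gtrsim\delta^{p+d-1-\alpha},\qquad \int f^pv\approx\int f^p\approx\delta^2.
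\]
Since $p+d-1-\alpha<2$, Theorems \ref{main}(1), \ref{two} and \ref{local} all fail for this $p$.

\subsection{The plane}
In the plane, circles can be made nearly tangent at a small cost in energy. We exploit this as follows.

\begin{prop}\label{plane}
There are a compact set $E\subset\R^2$ with $\Cp(E)>0$ and a compact null set which contains, for each $x\in E$, a circle with center $x$ and radius in $[1,2]$.
\end{prop}

By \eqref{equil} and \eqref{energy}, the equilibrium measure $\mu$ of $E$ satisfies $\mu(K)\le2\Cp(K)$ for all compact $K$. So $\mathcal C\mu$ is finite off $E$. Testing on the indicator of the null set shows that Theorems \ref{main}(1), \ref{local} and \ref{centers} are false for $d=2$, whatever the value of $p<\infty$.

\begin{proof}
We identify a circle with a point $(x,t)\in\R^2\times(1,2)$. For a measure $\lambda$ on $\R^3$, let $\bar\lambda$ be its projection to the $x$-plane. Let $\Gamma$ be the arc of unit vectors with polar angle in $[0,\pi/4]$, and put $\Gamma(Z)=\{x+t\omega:(x,t)\in Z,\ \omega\in\Gamma\}$.

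\emph{Step 1: a building block.} Fix $n\ge2$, $L=n^2$ and $0<\kappa\le L^{-n}$. Put $e_i=(1,i/n)$, and for $s\in\{0,\dots,L-1\}^n$ define
\[
\gamma(s)=\sum_{i=1}^ns_iL^{-i}e_i,\qquad \rho(s)=\sum_{i=1}^ns_iL^{-i}|e_i|.
\]
Let $\beta$ be the distribution of $\kappa(\gamma(s)+L^{-n}u,-\rho(s))\in\R^3$, where $s$ is uniform and $u$ is independent and uniform in the unit disc. The first coordinates of the points $\gamma(s)$ are the distinct multiples of $L^{-n}$ in $[0,1)$. Hence every disc of radius $r$ has $\bar\beta$-measure $\lesssim\min\{1,r/\kappa,L^nr^2/\kappa^2\}$, and
\begin{equation}\label{block1}
I(\bar\beta)\lesssim\kappa^{-1}n\log n.
\end{equation}
We claim that for every $z_0=(x_0,t_0)$ with $1\le t_0\le2$,
\begin{equation}\label{block2}
|\Gamma(z_0+\supp\beta)|\lesssim\kappa/n^2.
\end{equation}
Use polar coordinates $(r,\theta)$ about $x_0$, with $\theta$ a unit vector. At a point of this set, $\theta$ lies within $O(\kappa)$ of $\Gamma$, and for some $s$
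\[
r=t_0-\kappa\sum_{i=1}^ns_iL^{-i}(|e_i|-e_i\cdot\theta)+O(\kappa L^{-n}).
\]
Given $\theta$, some $e_i$ makes an angle $O(1/n)$ with it, so that $|e_i|-e_i\cdot\theta=O(1/L)$. The terms with indices $i,\dots,n$ then add up to $O(L^{-i})$. There are $L^{i-1}$ choices of $s_1,\dots,s_{i-1}$, so $r$ lies in a set of length $O(\kappa/L)$. This proves \eqref{block2}.

\emph{Step 2: improving a measure.} Let $\lambda$ be a probability measure with compact support in an open set $U\subset\R^2\times(1,2)$, with $I(\bar\lambda)<\infty$, and let $\eta>0$. We find a probability measure $\lambda'$ with compact support in $U$ such that
\[
I(\bar\lambda')\le I(\bar\lambda)+\eta,\qquad |\Gamma(\supp\lambda')|<\eta.
\]
Choose $n$ large, then $N$ much larger, and put $\kappa=n^{3/2}/N$. Let $z_1,\dots,z_N$ be independent points with distribution $\lambda$, and let $\lambda'=N^{-1}\sum_j\delta_{z_j}*\beta$. For large $N$ its support lies in $U$. By \eqref{block2}, $|\Gamma(\supp\lambda')|\lesssim n^{-1/2}$. The kernel $|x|^{-1}$ is positive definite, so $I^{1/2}$ is a translation invariant norm and $I(\bar\lambda*\bar\beta)\le I(\bar\lambda)$. With \eqref{block1}, this gives
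\[
\mathbb E\,I(\bar\lambda')\le I(\bar\lambda*\bar\beta)+N^{-1}I(\bar\beta)\le I(\bar\lambda)+Cn^{-1/2}\log n.
\]
So some choice of the points $z_j$ works.

\emph{Step 3: iteration.} Let $\Gamma_1,\Gamma_2,\dots$ run periodically through the eight rotations of $\Gamma$ by multiples of $\pi/4$. Step 2 applies to each of them. Start with normalized Lebesgue measure $\lambda_0$ on a ball, inside an open set $U_0$ which is relatively compact in $\R^2\times(1,2)$. Inductively we obtain probability measures $\lambda_j$ and open sets $U_j$ such that
\[
\supp\lambda_j\subset U_j\subset\overline{U_j}\subset U_{j-1},\qquad I(\bar\lambda_j)\le I(\bar\lambda_{j-1})+2^{-j},\qquad |\Gamma_j(\overline{U_j})|<2^{-j}.
\]
Here $U_j$ is a sufficiently small neighborhood of $\supp\lambda_j$. The circles in the compact set $Z=\bigcap_j\overline{U_j}$ have a compact union of measure zero. A weak limit point $\lambda$ of the $\lambda_j$ is a probability measure on $Z$, and $I(\bar\lambda)<\infty$ by lower semicontinuity. So the projection $E$ of $Z$ to the $x$-plane has positive capacity.
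\end{proof}

\end{document}
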